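\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}

\title{Polynomial upper bounds for sign-based pivot rules\\ on realizable cubes and linear programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A pivot rule is \emph{sign-based} if it decides from the signs in the dictionaries it has visited and never reads a number.
We show that such a rule can finish in \emph{polynomially} many pivots.
We give a deterministic sign-based rule that solves every P-matrix linear complementarity problem of order $n$ with $O(n^4)$ simple principal pivots.
In the language of Unique Sink Orientations (USO), it walks along outgoing edges to the sink of every realizable $n$-cube, cyclic or not.
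If jumps are allowed, $O(n^3)$ vertex evaluations suffice; the best published bounds were exponential.
We also give a sign-based criss-cross rule that solves \emph{every} linear program with $O(n^4)$ admissible pivots, with no assumption on degeneracy, feasibility or boundedness.
These bounds count pivots. The rules can be computed in polynomial space, but we do not know how to compute them in polynomial time.
\end{abstract}

\section{Introduction}\label{sec:intro}
Can linear programs (LP) be solved with polynomially many pivots?
Since the cubes of Klee and Minty \cite{KM}, one proposed rule after another has met its counterexample.
The history-based rules of Zadeh \cite{Zadeh} and of Cunningham and Johnson \cite{Cun} were among the last to fall.
Thomas \cite{Thomas} proved that all three are exponential on abstract cubes, and asked what happens on actual LP.
For the rules of Cunningham and Zadeh, exponential lower bounds on LP are known \cite{AF,DFH}.

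These rules use very little information: they see which pivots are improving, and they remember the past.
One may suspect that this is why they fail, and that no rule with so little information can succeed.
We study this question.
Call a deterministic rule \emph{sign-based} if its next pivot is a function of the bases visited so far and the signs seen at those bases.

We prove \emph{polynomial upper bounds} for sign-based rules in two classical settings: principal pivoting for P-matrix problems, and criss-cross pivoting for LP.

\subparagraph*{Unique Sink Orientations} are orientations of the cube in which every face has exactly one sink.
Stickney and Watson \cite{StW} obtained them from the linear complementarity problem with a P-matrix (P-LCP), and Szab\'o and Welzl \cite{SW} began their study in the oracle model.
In that model, an algorithm names a vertex and learns the directions of the incident edges. Only these \emph{vertex evaluations} are counted.
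A USO that comes from a P-LCP is called \emph{realizable}.
This is the class that motivates the model: it captures LP and strictly convex quadratic programming \cite{GS}.

\subparagraph{Prior work and open questions.}
The best published algorithms for USO use $O(1.61^n)$ vertex evaluations deterministically \cite{SW} and $O(1.438^n)$ with randomization (see \cite{HZ}).
For acyclic USO there is G\"artner's randomized bound $e^{2\sqrt n}$ \cite{G02}, which Hansen and Zwick \cite{HZ} have just improved to $e^{\sqrt{(2+o(1))n}}$.
Weber and Widmer \cite{WW} ask whether realizability can be exploited, and show that it can within the class of Matou\v{s}ek-type USO.
For realizable USO in general, we know of no published bound better than the exponential ones above.

A rule that may only follow outgoing edges is known as a simple principal pivoting rule.
A directed path of length at most $n$ to the sink always exists \cite{StW}, but no sign-based rule was known to find a short one.
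For example, the uniformly random rule can take superexponential time on realizable cubes \cite{Morris}.

The situation for LP is parallel.
Terlaky's criss-cross rule \cite{Ter} reads only signs and is finite, but it is exponential \cite{Roos}.
Sequences of $O(n)$ admissible pivots exist \cite{FLN,FT00}, but their construction uses a solution of the LP.
The search for a polynomial criss-cross rule is a long-standing open problem \cite{FT97}.
On the negative side, Disser, Loho, Maat and Mosis \cite{DLMM} have begun to prove lower bounds for whole classes of rules with restricted information and memory.
The recent strongly polynomial algorithms for LP (see \cite{SPLP}) compute with the input numbers, so they do not bear on sign-based rules.

\subparagraph{Our results.}
Theorem~\ref{thm:cube} gives a sign-based rule that reaches the sink of every realizable $n$-USO in $O(n^4)$ steps, from any starting vertex.
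The same bound holds for the simplex method on every polytope that is combinatorially a cube.
Theorem~\ref{thm:lp} gives a sign-based criss-cross rule that solves every LP in $O(n^4)$ pivots.
It also covers convex quadratic programs and all complementarity problems with a sufficient matrix.
These two theorems are the main results.

Theorem~\ref{thm:query} is a warm-up: $O(n^3)$ vertex evaluations find the sink of a realizable USO.
We also derive a sign-based simplex rule that does not stall on any LP (Corollary~\ref{cor:stall}).

\subparagraph{Our methods.}
The rule keeps track of the instances consistent with its history and predicts by majority vote.
This is the halving algorithm of learning theory \cite{Lit}.
Komargodski, Naor and Yogev \cite{KNY} applied it to total search problems on succinctly described objects.
Our warm-up is their argument, combined with the fact that there are only $2^{O(n^3)}$ realizable USO \cite{FGKS}.

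A pivot rule faces an additional obstacle: it cannot go wherever it likes, and an informative vertex may be far away or unreachable.
Following a short path of one consistent instance does not help, since the walk may refute that instance alone.
Our main observation is that the \emph{majority predictions themselves} always contain a short path, either to a solution or to a vertex where no majority exists.
To find it, we run the recursion behind the classical least-index rules \cite{Murty,Ter} on the predictions.
That recursion has exponential size but linear depth, and its correctness rests on comparing only \emph{two} dictionaries at a time.
Any two majority predictions hold in a common instance, so the recursion is valid for them.
The rule explores the whole recursion internally and walks along just one branch.

\subparagraph{Pivots versus time.}
Our results do not give a polynomial-time algorithm.
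The computation between pivots is exponential, as the vertex evaluation model permits.
Nor do we bound the monotone simplex method on general polytopes.
What we show is that, in the settings above, signs and memory provide all the \emph{information} needed.
The remaining difficulty is computational: one cannot rule out polynomial-time sign-based rules there without proving $\mathsf{P}\ne\mathsf{PSPACE}$ (Section~\ref{sec:lp}).

\section{Preliminaries}\label{sec:prel}
Vertices of the $n$-cube are subsets of $[n]$, and $\oplus$ denotes symmetric difference.
For $C\subseteq[n]$, the face spanned by $C$ at $v$ is $F(C,v)=\{u : u\oplus v\subseteq C\}$.
The \emph{outmap} $s(v)$ of an orientation is the set of coordinates of the edges leaving $v$.
Logarithms are to base $2$.

\begin{lemma}[\cite{SW}]\label{lem:sw}
A map $s:2^{[n]}\to2^{[n]}$ is the outmap of a USO if and only if $(u\oplus v)\cap(s(u)\oplus s(v))\neq\emptyset$ for all $u\ne v$.
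\end{lemma}

An LCP of order $n$ is given by $M\in\mathbb{R}^{n\times n}$ and $q\in\mathbb{R}^n$.
It asks for $w,z\ge0$ with $w=q+Mz$ and $w_iz_i=0$ for all $i$.
We write $x=(w,z)$ and call $\{w_i,z_i\}$ the $i$th \emph{pair} of variables.
A set $v\subseteq[n]$ declares $z_i$ basic for $i\in v$ and $w_i$ basic for $i\notin v$.
It is a \emph{basis} if the equations can be solved uniquely for these variables.
Let $B_i$ and $N_i$ be the basic and the nonbasic variable of pair $i$.
The resulting \emph{dictionary} is
\begin{equation}\label{eq:dict}
x_{B_i}=\bar q_i+\sum_{j\in[n]}\bar M_{ij}\,x_{N_j}\qquad(i\in[n]).
\end{equation}
Its \emph{basic solution} sets all nonbasic variables to zero.

If $M$ is a P-matrix, meaning that all its principal minors are positive, then every $v$ is a basis.
If moreover no $\bar q_i$ is ever zero, then $s(v)=\{i:\bar q_i<0\}$ is the outmap of a USO whose sink gives the solution \cite{StW}.
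These are the \emph{realizable} USO.

The \emph{sign table} of an LCP lists its bases and, for each of them, the signs in $\{-,0,+\}$ of all $\bar q_i$ and $\bar M_{ij}$.
We count sign tables as in \cite{FGKS}, using the following form of Warren's theorem \cite[Theorem 6.2.1]{Mat}.
For $m\ge N\ge2$, any $m$ real polynomials of degree at most $d$ in $N$ variables have at most $(50dm/N)^N$ sign vectors.
Throughout, let
\[L(n)=(n^2+n)(2n+5).\]

\begin{lemma}\label{lem:count}
LCPs of order $n$ have at most $2^{L(n)}$ different sign tables.
In particular, there are at most $2^{L(n)}$ realizable $n$-USO.
\end{lemma}
\begin{proof}
By Cramer's rule, the sign table is determined by the signs of the $n\times n$ minors of the matrix $(I,-M,q)$.
There are $\binom{2n+1}{n}\le4^n$ of them.
Each is a polynomial of degree at most $n$ in $N=n^2+n$ variables.
So the number of sign tables is at most $(50\cdot4^n/(n+1))^N\le2^{(2n+5)N}$.
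\end{proof}

\section{A warm-up: vertex evaluations}\label{sec:query}
\begin{theorem}\label{thm:query}
A deterministic algorithm finds the sink of every realizable $n$-USO with at most $L(n)+1=O(n^3)$ vertex evaluations.
\end{theorem}
\begin{proof}
Let $\cV$ be the set of realizable $n$-USO that agree with the evaluations made so far.
Say that $v$ has the \emph{majority outmap} $g(v)$ if more than half of $\cV$ has outmap $g(v)$ at $v$.

If some vertex has no majority outmap, evaluate it.
Whatever the answer, at most half of $\cV$ remains.

Otherwise $g$ is defined everywhere.
Two majorities intersect, so for any $u\ne v$ some USO in $\cV$ agrees with $g$ at both $u$ and $v$.
By Lemma~\ref{lem:sw}, $g$ is therefore the outmap of a USO, although perhaps not a realizable one.
Evaluate the sink of $g$.
Either it is the true sink, or less than half of $\cV$ remains.

The true USO always stays in $\cV$.
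By Lemma~\ref{lem:count}, $\cV$ can be halved at most $L(n)$ times.
\end{proof}

\section{Polynomial upper bound on realizable cubes}\label{sec:cube}
\begin{theorem}\label{thm:cube}
There is a deterministic rule that sees only the outmaps of the visited vertices, moves only along outgoing edges, and reaches the sink of every realizable $n$-USO from every starting vertex in at most $n(L(n)+1)=O(n^4)$ steps.
\end{theorem}

We describe the rule in a form that also serves the next section.
There is a finite set of \emph{positions} and a finite class $\cC$ of \emph{instances}.
An instance assigns a \emph{view} to some of the positions, including the starting one.
The view at a position determines whether the position is \emph{terminal} and which \emph{moves} are allowed there.
An allowed move always leads to a position at which the instance has a view.
In this section, positions are vertices, views are outmaps, moves follow outgoing edges, and the terminal view is $\emptyset$.

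A \emph{guess} is a partial map $g$ from positions to views with the following property:
\begin{quote}
for any two positions in the domain of $g$, not necessarily distinct, some instance agrees with $g$ at both.
\end{quote}
A guess need not agree with any instance everywhere.
A \emph{$g$-walk} of length $k$ is a sequence of positions $v_0,\dots,v_k$ such that, for each $i<k$, the view $g(v_i)$ is defined and allows the move to $v_{i+1}$.
It \emph{escapes} if $g(v_k)$ is undefined.
It is \emph{conclusive} if it escapes or $g(v_k)$ is terminal.
We say that $\cC$ has \emph{depth at most $D$} if, for every guess $g$, every position starts a conclusive $g$-walk of length at most $D$.

\subparagraph{The rule.}
Suppose that $\cC$ has depth at most $D$.
Fix positive weights $\pi$ on $\cC$ with total at most $1$.
The rule works in phases. Each phase consists of three steps.
\begin{enumerate}[(1)]
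\item Let $\cV$ be the set of instances that agree with all views seen so far.
For each position $v$, let $g(v)$ be the view assigned to $v$ by instances that carry more than half of the weight of $\cV$, if there is such a view.
\item Take the first conclusive $g$-walk of length at most $D$ from the current position, in some fixed order of walks.
\item Follow this walk, keeping $g$ fixed.
On reaching a position where $g$ is undefined or differs from the true view, end the phase; we say that it \emph{fails}.
On reaching a position whose true view is terminal, stop.
\end{enumerate}
Since two majorities intersect, $g$ is a guess, so the walk in (2) exists.
The rule leaves a position only when the true view there is the predicted one. Hence every move it makes is allowed.

\begin{lemma}\label{lem:halving}
On an instance $\psi\in\cC$, at most $\log(1/\pi(\psi))$ phases fail.
The rule reaches a terminal position within $D(\log(1/\pi(\psi))+1)$ moves.
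\end{lemma}
\begin{proof}
When a phase fails, the view just seen is not a majority view.
So the weight of $\cV$ drops by a factor of at least $2$.
This weight is at most $1$ initially and never falls below $\pi(\psi)$, which proves the first claim.
If a phase reaches the end of its walk without failing, then $g$ is defined and correct there.
The walk is conclusive, so that position is terminal.
Finally, each phase makes at most $D$ moves.
\end{proof}

\subparagraph{Short walks in a guess.}
It remains to bound the depth.

\begin{lemma}\label{lem:cubedepth}
Every class of $n$-USO has depth at most $n$.
\end{lemma}
\begin{proof}
Fix a guess $g$. We prove the following by induction on $|C|$, for all $C\subseteq[n]$ and all $v$.
\begin{quote}
There is a $g$-walk from $v$ inside $F(C,v)$, of length at most $|C|$, that escapes or ends at a vertex $u$ with $g(u)\cap C=\emptyset$.
\end{quote}
The lemma is the case $C=[n]$.

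If $g(v)$ is undefined or disjoint from $C$, the walk of length $0$ will do.
This covers $C=\emptyset$.
Otherwise choose $r\in g(v)\cap C$ and form two walks.
The walk $W_0$ is given by the induction hypothesis for $C\setminus\{r\}$ and $v$.
The walk $W_1$ first moves to $v\oplus\{r\}$ and then follows the walk given by the induction hypothesis for $C\setminus\{r\}$ and $v\oplus\{r\}$.
Both lie in $F(C,v)$ and have length at most $|C|$.
If one of them escapes, we are done.

Otherwise, let $u_0$ and $u_1$ be their last vertices.
They differ in coordinate $r$ and agree outside $C$.
Moreover, $g(u_0)\cap C$ and $g(u_1)\cap C$ are subsets of $\{r\}$.
Some USO agrees with $g$ at both vertices, so by Lemma~\ref{lem:sw} these two subsets are different.
Thus one of them is empty, and the corresponding walk is as required.
\end{proof}

Now let $\cC$ be the class of realizable $n$-USO, with equal weights.
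Lemmas~\ref{lem:count}, \ref{lem:halving} and~\ref{lem:cubedepth} together prove Theorem~\ref{thm:cube}.
Acyclicity was not used.

Other choices of $\cC$ and $\pi$ give two further bounds.

\begin{corollary}\label{cor:classes}
\begin{enumerate}[(a)]
\item There is a simplex rule that sees only the outmaps of the visited vertices and takes $O(n^4)$ steps on every polytope that is combinatorially an $n$-cube, for every linear objective that is not constant on an edge.
\item There is a single rule that takes $O(nS\log S)$ steps on every $n$-USO whose outmap has a Boolean circuit of size $S\ge n$. It knows neither the circuit nor $S$.
\end{enumerate}
\end{corollary}
\begin{proof}
(a) Use the slacks of the facets through one vertex as coordinates.
This gives an LP with $n$ nonnegative variables and $n$ further inequalities, and hence an LCP of order $2n$ (see Section~\ref{sec:lp}).
Edge directions are signs of reduced costs, so they are determined by the sign table.
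Thus at most $2^{L(2n)}$ orientations occur, and all of them are USO.

(b) Fix a prefix-free code that describes a circuit of size $S$ with $O(S\log S)$ bits.
Give each USO the weight $2^{-\ell}$, where $\ell$ is the length of its shortest description.
These weights sum to at most $1$ by Kraft's inequality.
\end{proof}

By (b), no family of USO with polynomial-size circuits can be hard for all history-based rules.

\section{Polynomial upper bound for linear programs}\label{sec:lp}
\begin{theorem}\label{thm:lp}
There is a sign-based rule that takes every LCP of order $n$ with a sufficient matrix, from any basis, to a terminal dictionary with at most $n(L(n)+1)=O(n^4)$ admissible pivots.
In particular, a sign-based criss-cross rule solves every LP with $n$ variables, slacks included, within this number of pivots.
\end{theorem}

We first define the terms.
Let $U=\{(w,z):w=Mz\}$, so that $U^\perp=\{(y,-M^{T}y):y\in\mathbb{R}^n\}$.
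The \emph{pair products} of a vector in $\mathbb{R}^{2n}$ are the $n$ products of its two entries in each pair.
The matrix $M$ is \emph{sufficient} \cite{CPV} if the following hold.
\begin{enumerate}[(S1)]
\item If all pair products of a vector in $U$ are $\le0$, then they are all zero.
\item If all pair products of a vector in $U^\perp$ are $\ge0$, then they are all zero.
\end{enumerate}
P-matrices and positive semidefinite matrices are sufficient \cite{CPV}.
The latter arise from convex quadratic programs.

The dictionary \eqref{eq:dict} at a basis $v$ allows the following \emph{admissible pivots} at an index $r$ with $\bar q_r<0$.
\begin{itemize}
\item If $\bar M_{rr}>0$, the \emph{diagonal pivot} to $v\oplus\{r\}$.
\item If $\bar M_{rr}=0$ and $\bar M_{rs}>0$, the \emph{exchange pivot} to $v\oplus\{r,s\}$.
\end{itemize}
For $C\subseteq[n]$, we call the dictionary \emph{$C$-terminal} if
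\begin{enumerate}[(T1)]
\item $\bar q_i\ge0$ for all $i\in C$, or
\item there is $t\in C$ with $\bar q_t<0$ and $\bar M_{tj}\le0$ for all $j\in C$.
\end{enumerate}
It is \emph{terminal} if it is $[n]$-terminal.
Then either its basic solution solves the LCP, or row $t$ proves infeasibility.
All these notions depend only on signs.

\subparagraph{Linear programs.}
The LP $\max\{c^T\xi: A\xi\le b,\ \xi\ge0\}$ corresponds to the LCP with
\[M=\begin{pmatrix}0&A^T\\-A&0\end{pmatrix},\qquad q=\begin{pmatrix}-c\\ b\end{pmatrix}.\]
This matrix is skew-symmetric and hence sufficient.
Indices of the LCP are the variables of the LP, including slacks, and bases correspond to bases.
The dictionary \eqref{eq:dict} consists of the usual primal dictionary together with its dual.
Thus $\bar q_i$ is the value of $i$ if $i$ is basic in the LP, and minus its reduced cost otherwise.

Here every admissible pivot is an exchange, and it is one ordinary LP pivot.
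Either a negative basic variable leaves and a variable that can increase it enters, or an improving variable enters and a variable that it decreases leaves.
These are exactly the admissible pivots of the criss-cross method \cite{FT97}.
A terminal dictionary is optimal, primal inconsistent or dual inconsistent.
So the second statement of Theorem~\ref{thm:lp} follows from the first.

\subparagraph{Two facts about dictionaries.}
The next two lemmas are the standard ingredients in the finiteness proof of the least-index criss-cross method \cite{HRT,FNT}.
We prove them in the form we need.
Row $t$ of \eqref{eq:dict} defines a vector $y^t\in\mathbb{R}^{2n}$ with entry $1$ at $B_t$, entry $-\bar M_{tj}$ at each $N_j$, and zeros elsewhere.
It satisfies $\langle y^t,x\rangle=\bar q_t$ for every solution $x$ of $w=q+Mz$.
In particular, $y^t\in U^\perp$.

\begin{lemma}\label{lem:pivot}
Let $M$ be sufficient. Every admissible pivot leads to a basis.
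A dictionary that is not $C$-terminal has an admissible pivot that changes only indices in $C$.
\end{lemma}
\begin{proof}
Consider the vector in $U$ whose nonbasic entries are $1$ at $N_r$ and $0$ elsewhere.
Its only possibly nonzero pair product is $\bar M_{rr}$, so $\bar M_{rr}\ge0$ by (S1).
If the dictionary is not $C$-terminal, there are $r,s\in C$ with $\bar q_r<0$ and $\bar M_{rs}>0$.
So either the diagonal pivot at $r$ or the exchange of $r$ and $s$ is admissible.

A diagonal pivot has a nonzero pivot element.
For an exchange, suppose that $\bar M_{sr}\ge0$, and consider $\lambda y^r+y^s\in U^\perp$ for a very negative $\lambda$.
Its pair products are $-\lambda\bar M_{sr}\ge0$ at $r$, $-\lambda\bar M_{rs}-\bar M_{ss}>0$ at $s$, and zero elsewhere.
This contradicts (S2).
Hence $\bar M_{sr}<0$, and the $2\times2$ pivot block has determinant $-\bar M_{rs}\bar M_{sr}>0$.
\end{proof}

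\begin{lemma}\label{lem:two}
Let $M$ be sufficient and $r\in C$. Let $u,u'$ be bases with $r\in u\oplus u'\subseteq C$.
If both dictionaries are $(C\setminus\{r\})$-terminal, then one of them is $C$-terminal.
\end{lemma}
\begin{proof}
Suppose that neither is $C$-terminal.
Let $\alpha$ and $\beta$ be the two variables of pair $r$, with $\alpha$ basic at $u$ and $\beta$ basic at $u'$.
In the pairs outside $C$, the two bases have the same basic variables.
The basis $u$ is of one of two types.
\begin{description}
\item[Type 1:] (T1) holds for $C\setminus\{r\}$ and $\bar q_r<0$.
The basic solution $x$ then has $x_\alpha<0$ and $x_\beta=0$.
It is nonnegative on the pairs in $C\setminus\{r\}$, and zero on the nonbasic variables outside $C$.
\item[Type 2:] (T2) holds for $C\setminus\{r\}$ with some row $t$, and $\bar M_{tr}>0$.
The vector $y=y^t$ then has $y_\beta<0$ and $y_\alpha=0$.
It is nonnegative on the pairs in $C\setminus\{r\}$, and zero on the basic variables outside $C$.
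\end{description}
In the same way, $u'$ gives a vector $x'$ or $y'$, with the roles of $\alpha$ and $\beta$ swapped.

Suppose that both bases have type 1. Then $x-x'\in U$, and its pair product at $r$ is negative.
At $i\in C\setminus\{r\}$ the product is $(w_i-w_i')(z_i-z_i')=-w_iz_i'-w_i'z_i\le0$.
Outside $C$ it is zero.
This contradicts (S1).

Suppose that both have type 2. Then $y+y'\in U^\perp$.
Its pair products are positive at $r$, nonnegative on $C\setminus\{r\}$, and zero outside $C$.
This contradicts (S2).

Finally, suppose that $u$ has type 1 and $u'$ has type 2; the remaining case is symmetric.
Then $\langle y',x\rangle$ equals the right-hand side of the row that defines $y'$, which is negative.
But pair $r$ contributes $y'_\alpha x_\alpha>0$ to this inner product, the other pairs in $C$ contribute nonnegative terms, and the pairs outside $C$ contribute zero.
This is again a contradiction.
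\end{proof}

\subparagraph{The behavior of the rule.}
We use the rule of Section~\ref{sec:cube}.
Positions are the subsets of $[n]$, and instances are the sign tables of LCPs with a sufficient matrix, with equal weights.
The view at a basis is the sign pattern of its dictionary, and the moves are the admissible pivots.

\begin{lemma}\label{lem:lcpdepth}
For every guess $g$, every $C\subseteq[n]$ and every position $v$, there is a $g$-walk from $v$ inside $F(C,v)$, of length at most $|C|$, that escapes or ends at a position $u$ where $g(u)$ is $C$-terminal.
\end{lemma}
\begin{proof}
We use induction on $|C|$.
If $g(v)$ is undefined or $C$-terminal, take the walk of length $0$.
This covers $C=\emptyset$.

Otherwise, since $g(v)$ is the view of some instance, Lemma~\ref{lem:pivot} gives an admissible pivot from $v$ to a position $v'\in F(C,v)$.
Choose $r\in v\oplus v'$.
Let $W_0$ be the walk given by the induction hypothesis for $C\setminus\{r\}$ and $v$.
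Let $W_1$ be the pivot to $v'$, followed by the walk given by the induction hypothesis for $C\setminus\{r\}$ and $v'$.
Both lie in $F(C,v)$ and have length at most $|C|$.
If one of them escapes, we are done.

Otherwise their last positions $u,u'$ satisfy $r\in u\oplus u'\subseteq C$, and both $g(u)$ and $g(u')$ are $(C\setminus\{r\})$-terminal.
Some LCP with a sufficient matrix has these two views at $u$ and $u'$.
By Lemma~\ref{lem:two}, one of the views is $C$-terminal.
\end{proof}

With $C=[n]$, this shows that the depth is at most $n$.
Lemmas~\ref{lem:count} and~\ref{lem:halving} now prove Theorem~\ref{thm:lp}.
For a P-matrix, every $\bar M_{rr}$ is positive and all pivots are diagonal.
So Theorem~\ref{thm:lp} also extends the bound of Theorem~\ref{thm:cube} to degenerate P-LCP.

\subparagraph{Stalling.}
Cunningham \cite{Cun} introduced his rule to prevent long runs of degenerate pivots in the network simplex method.
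For general LP, Kukharenko and Sanit\`a \cite{KS} achieve this with a rule that is given an improving feasible direction.
Lemma~\ref{lem:lcpdepth} achieves it with sign-based choices alone.

\begin{corollary}\label{cor:stall}
There is a primal simplex rule whose choices are sign-based and which has the following property on every LP with $n$ variables, slacks included.
A run with $k$ nondegenerate pivots contains at most $n(L(n)+k+1)$ degenerate pivots.
\end{corollary}
\begin{proof}
At a feasible basis, let $C$ be the set of variables of value zero.
Run the rule with the walks of Lemma~\ref{lem:lcpdepth} for this $C$, and treat the $C$-terminal views as terminal.
No variable is negative.
So an admissible pivot inside $C$ brings in an improving variable and removes a blocking variable of value zero.
This is a degenerate simplex pivot, and it does not change $C$.

A $C$-terminal dictionary is either optimal or has an improving column that no variable of value zero blocks.
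In the second case, let that column enter.
The ratio test then gives a nondegenerate pivot or proves unboundedness.
After a nondegenerate pivot, recompute $C$ and continue, keeping the history.
By the halving argument of Lemma~\ref{lem:halving}, at most $L(n)$ phases fail in the whole run.
At most $k+1$ phases do not fail, and each phase has at most $n$ pivots.
\end{proof}

\subparagraph{Computing the next pivot.}
Renegar \cite{Ren} proved the following (see \cite{KP} for this formulation).
Given $m$ integer polynomials of degree at most $d$ in $N$ variables, with coefficients of at most $\ell$ bits, their realizable sign vectors can be enumerated in work space $(\log\ell)\,(N\log(md))^{O(1)}$.
For the minors in Lemma~\ref{lem:count}, this is polynomial in $n$.

Our proofs use only that each instance is a USO, or that it satisfies the conclusions of Lemmas~\ref{lem:pivot} and~\ref{lem:two}.
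Both conditions can be checked on a sign vector in polynomial space.
So we may weight equally all realizable sign vectors that pass the check, and the bounds of Theorems~\ref{thm:cube} and~\ref{thm:lp} remain valid.
A value $g(v)$ is then computed by counting sign vectors, and a conclusive walk is found by a search of depth $n$.
Thus the next pivot is computable from the history in polynomial space.
If $\mathsf{P}=\mathsf{PSPACE}$, both rules run in polynomial time.

\section{Conclusions}
We have shown that, with memory, signs alone lead to a solution in polynomially many pivots, both on realizable cubes and in the criss-cross method for all LP.
The lower bounds known for particular history-based rules therefore cannot be extended to all such rules in these settings.

Three problems remain open.
The most important is whether the majority vote can be replaced by something computable in polynomial time.
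For P-LCP, this would give a polynomial-time algorithm.
The second is whether a sign-based rule can be polynomial for the monotone simplex method on all polytopes.
A positive answer would imply the polynomial Hirsch conjecture.
The third is to determine the right exponents; we have no reason to think that $n^3$ and $n^4$ are optimal.

\end{document}
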